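\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\del}{\partial}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Rea}{Re}
\begin{document}
\title[Quantum Liouville action and K\"ahler metrics]
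{Quantum Liouville action, accessory parameters\\
and K\"ahler metrics on $\cM_{0,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the theorem of Takhtajan and Zograf on the K\"ahler potential
of a $2$-sphere with conical singularities holds before the semi-classical
limit is taken. For every coupling constant $\gamma\in(0,2)$ and all orders
with $\alpha_i<1$, $\sum\alpha_i>2$, the logarithm of the $n$-point function
of quantum Liouville theory, $n\geq4$, is a K\"ahler potential on $\cM_{0,n}$
if and only if all the orders are positive. The resulting metric is induced
by a holomorphic immersion of the Teichm\"uller space into a projective
Hilbert space. As $\gamma\to0$, the potential, the accessory parameters and
the metric have complete asymptotic expansions in the $C^\infty$ topology,
whose leading terms are their classical counterparts.
\end{abstract}

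\maketitle

\section{Introduction}
The relation between accessory parameters and the Liouville action came to
the theory of uniformization from quantum field theory. We begin with its
classical form. Let $n\geq4$, and let $\alpha=\{\alpha_1,\dots,\alpha_n\}$ be
real numbers such that
\begin{equation}\label{orders}
\alpha_i<1,\qquad \chi=\sum_{i=1}^n\alpha_i-2>0.
\end{equation}
By Picard's theorem, the Riemann sphere carries a unique conformal metric
$e^\vphi|dx|^2$ of curvature $-1$ with conical singularities of orders
$\alpha_i$ at given points $z_1,\dots,z_n$. If $z_{n-2}=0$, $z_{n-1}=1$ and
$z_n=\infty$, the remaining points range over a domain
$\cZ_n\subset\CC^{n-3}$ isomorphic to $\cM_{0,n}$. The accessory parameters
$c_i$ are the residues of $\vphi_{xx}-\frac12\vphi_x^2$ at the points $z_i$.
Takhtajan and Zograf \cite{TZ}, extending their work \cite{ZT} on cusps,
proved that the critical value $S_\alpha$ of the Liouville action satisfies
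\begin{equation}\tag{I}
c_i=-\frac1{2\pi}\frac{\del S_\alpha}{\del z_i},
\end{equation}
and that, when all $\alpha_i>0$,
\begin{equation}\tag{II}
\frac{\del c_i}{\del\bar z_k}=\frac1{2\pi}\left\langle
\frac{\del}{\del z_i},\frac{\del}{\del z_k}\right\rangle_\alpha
\end{equation}
for a positive definite metric of Weil-Petersson type. Thus $-S_\alpha$ is a
K\"ahler potential.\footnote{Formula (I) was also proved in \cite{CMS}. The
conical K\"ahler metrics in higher genus are studied in \cite{ST}.}

In Polyakov's picture, $S_\alpha$ is only the leading term of a quantity that
depends on a coupling constant $\gamma$. This is the \emph{quantum Liouville
action}
\[
S_{\alpha,\gamma}=-\frac{4\pi}{Q^2}\log
\bigl\langle V_{Q\alpha_1}(z_1)\cdots V_{Q\alpha_n}(z_n)\bigr\rangle+\text{const},
\qquad Q=\frac2\gamma+\frac\gamma2 .
\]
The correlation function on the right was constructed for $0<\gamma<2$ by
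David, Kupiainen, Rhodes and Vargas \cite{DKRV} under the Seiberg bounds,
which in this normalization are exactly \eqref{orders}. The quantum
counterpart of (I) is the Ward identity of \cite{KRV1}. Lacoin, Rhodes and
Vargas \cite{LRV} found the leading asymptotics as $\gamma\to0$ at a fixed
configuration of points and derived (I) from it.

The quantum counterpart of (II) is the assertion that the complex Hessian of
$-S_{\alpha,\gamma}$ is positive definite. For compact surfaces such an
assertion was put forward by Takhtajan and Teo \cite[\S9]{TT}, in the setting
of the modular geometry of Friedan and Shenker \cite{FS}. They obtained the
quantum metric as a formal power series, and asked for a geometric and
non-perturbative interpretation. The closest rigorous result is the conformal
bootstrap of Guillarmou, Kupiainen, Rhodes and Vargas \cite{GKRV1,GKRV2}, which
writes the correlation function as an integral of squared moduli of conformal
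blocks.\footnote{The blocks are studied globally on the Teichm\"uller space in
\cite{BGKRX}.} Where it applies, it shows that the Hessian is
\emph{semi}-definite. On the sphere it requires two disjoint pairs of points
with $\alpha_i+\alpha_j>1$. In particular, it does not apply if all the cone
angles are at least $\pi$.

The purpose of this paper is to prove that $-S_{\alpha,\gamma}$ is a K\"ahler
potential on the whole of $\cM_{0,n}$, for every $\gamma\in(0,2)$ and in the
full range of orders of (II), and that this range is sharp. Section 2 collects
the definitions and the results that we quote. In Section 3 we show that the
correlation function is the squared norm of a holomorphic map into a Hilbert
space (Theorem \ref{T1}). In Section 4 we prove the main result, Theorem
\ref{T2}, by showing that this map is a projective immersion. In Section 5 we
prove that $S_{\alpha,\gamma}$ has an expansion to all orders in $\gamma^2$
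that can be differentiated any number of times (Theorem \ref{T3}). The metric
of \cite{TZ} is therefore the member $\gamma=0$ of a family of K\"ahler metrics.
This answers the question of \cite{TT} in its version for spheres with conical
singularities. Cusps and higher genus are not treated.

\section{Background material}

We write $d=n-3$ and $|x|_+=\max\{|x|,1\}$, and denote by $\DD^*$ the punctured
unit disk and by $\cC_n$ the space of $n$-tuples of distinct points of $\CC$.

The classical field satisfies $\vphi_{x\bar x}=\frac12e^\vphi$ and
$\int e^\vphi d^2x=2\pi\chi$, and
\begin{equation}\label{as}
\vphi(x)=-2\sum_{i<n}\alpha_i\log|x-z_i|+2\chi\log|x|_++O(1)
\end{equation}
on $\CC$, locally uniformly on $\cZ_n$. Let $\vphi_i^\eps$ be the mean of
$\vphi$ over the circle $|x-z_i|=\eps$ (over $|x|=1/\eps$ if $i=n$), and let
$X^\eps$ be the domain bounded by these circles. The classical action is
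\begin{multline}\label{action}
S_\alpha=\lim_{\eps\to0}\Bigl\{\int_{X^\eps}(|\vphi_x|^2+e^\vphi)\,d^2x
-2\pi\sum_{i<n}(\alpha_i\vphi_i^\eps+\alpha_i^2\log\eps)\\
+2\pi\bigl((2-\alpha_n)\vphi_n^\eps-(2-\alpha_n)^2\log\eps\bigr)\Bigr\}.
\end{multline}
It is a real-analytic function on $\cZ_n$ \cite{TZ}.

Fix $\gamma\in(0,2)$. The \emph{momenta} $\beta_i$, the conformal weights
$\Delta_i$, the exponent $s$ and the central charge $c_L$ are
\[
\beta_i=Q\alpha_i,\quad \Delta_i=\Delta(\beta_i)=\frac{\beta_i(2Q-\beta_i)}4,
\quad s=\frac{Q\chi}\gamma,\quad c_L=1+6Q^2 .
\]
Let $X$ be the Gaussian field on $\CC$ with covariance
$\log(|x|_+|y|_+/|x-y|)$, and let $M(dx)=\wick{e^{\gamma X(x)}}\,|x|_+^{-4}d^2x$
be its multiplicative chaos. For $z\in\cC_n$ put
\begin{equation}\label{Z}
Z_\beta(z)=\prod_{i<j}|z_i-z_j|^{-\beta_i\beta_j}\;\EE\,M_z^{-s},\qquad
M_z=\int_\CC\prod_{i=1}^n\Bigl(\frac{|x|_+}{|x-z_i|}\Bigr)^{\gamma\beta_i}M(dx).
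\end{equation}
The correlation function with cosmological constant $\mu$ is
$\gamma^{-1}\mu^{-s}\Gamma(s)Z_\beta$, and a M\"obius transformation $\psi$ of
the points multiplies $Z_\beta$ by $\prod|\psi'(z_i)|^{-2\Delta_i}$; see
\cite{DKRV} and \cite[\S1.2]{GKRV1}. The value at $z_n=\infty$ is defined as the
limit of $|z_n|^{4\Delta_n}Z_\beta$, which amounts to omitting the factors
$|z_i-z_n|$ and $|x-z_n|$ in \eqref{Z}. On $\cZ_n$ we set
\begin{equation}\label{Sq}
S_{\alpha,\gamma}=2\pi\chi-\frac{4\pi}{Q^2}\log\bigl((2\pi\chi)^sZ_\beta\bigr).
\end{equation}

We use the following standard properties of $M$ (see \cite{RV,DKRV}). Its law
is invariant under $x\mapsto1/x$, its total mass is integrable, and the mass
of a non-empty open set has all negative moments. For $b<Q$ and small $p>0$
there is $\theta>0$ such that
\begin{equation}\label{mom}
\EE\Bigl(\int_{|x-y|<\eps}|x-y|^{-\gamma b}M(dx)\Bigr)^p\leq C\eps^\theta,
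\qquad0<\eps\leq1,
\end{equation}
locally uniformly in $y\in\CC$ and $b<Q$. It follows that $\EE M_z^{-s}$ is
continuous on $\cC_n$. It also stays continuous when two points $y',y''$ with
momenta $b',b''>0$, $b=b'+b''<Q$, collide, since
$|x-y'|^{-\gamma b'}|x-y''|^{-\gamma b''}\leq|x-y'|^{-\gamma b}+|x-y''|^{-\gamma b}$.

Let $\zeta_j$ be the image of $z_j$ under the M\"obius transformation that
takes $z_1,z_{n-1},z_n$ to $0,1,\infty$, and put
\[
q_a=\frac{\zeta_{a+1}}{\zeta_{a+2}}\quad(1\leq a\leq d),\qquad
G_\beta(q)=|\zeta_2|^{2\Delta_1}\prod_{j=2}^{n-2}|\zeta_j|^{2\Delta_j}\;
Z_\beta(\zeta_1,\dots,\zeta_n).
\]
Then $Z_\beta(z)=|e(z)|^2G_\beta(q)$, where $e(z)$ is a product of real powers
of the differences $z_i-z_j$. For $\delta\in(0,\infty)^d$ let
\[
\cF_\delta(q)=q^\delta\sum_{N\in\ZZ_{\geq0}^d}b_N(\delta)\,q^N,\qquad b_0=1,
\]
be the Virasoro conformal block \cite{BPZ}. That is, $e\cF_\delta$ is the
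normalized matrix element of a chain of primary fields of weights
$\Delta_1,\dots,\Delta_n$, with the Verma module of central charge $c_L$ and
highest weight $\delta_a$ placed between $z_{a+1}$ and $z_{a+2}$. The $b_N$ are
polynomials in the $\Delta_i$, whose coefficients are real rational functions
of $\delta$, regular on $(0,\infty)^d$.

Let $\Upsilon$ be the entire function of the DOZZ formula \cite{ZZ,KRV2}. It is
real on $\RR$, positive on $(0,Q)$, and satisfies $\Upsilon(Q-x)=\Upsilon(x)$.
Its zeros, counted with multiplicity, are $-k\gamma/2-2l/\gamma$ and
$Q+k\gamma/2+2l/\gamma$ with $k,l\in\ZZ_{\geq0}$. For $P\in(0,\infty)^d$, the
product of the DOZZ constants along the chain has the form
\begin{equation}\label{rho}
\rho_\beta(P)=\frac{\kappa(\beta)\prod_{a=1}^d|\Upsilon(Q+\ii P_a)|^2}
{u(\beta_1,\beta_2;P_1)\,u(\beta_n,\beta_{n-1};P_d)
\prod_{a=1}^{d-1}\prod_\pm
\bigl|\Upsilon\bigl(\frac{\beta_{a+2}+\ii P_a\pm\ii P_{a+1}}2\bigr)\bigr|^2},
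\end{equation}
where
\[
u(b,b';P)=\prod_\pm\Upsilon\Bigl(\frac{b+b'-Q\pm\ii P}2\Bigr)
\Upsilon\Bigl(\frac{Q+b-b'\pm\ii P}2\Bigr).
\]
The factor $\kappa(\beta)$ collects $\prod\Upsilon(\beta_i)$, $1/\Gamma(s)$ and
the elementary normalizing factors. It is positive and real-analytic for
$\beta\in(0,Q)^n$, $\sum\beta_i>2Q$, so that $\rho_\beta>0$ for all such
$\beta$. Whenever $P$ occurs, $\delta$ stands for $(Q^2+P^2)/4$, taken
componentwise.

\begin{lemma}[{\cite[Theorem 1.1]{GKRV1}, \cite[Theorem 9.3]{GKRV2}}]\label{boot}
If $\beta\in(0,Q)^n$, $\beta_1+\beta_2>Q$ and $\beta_{n-1}+\beta_n>Q$, then the
series $\cF_\delta$ converges on $(\DD^*)^d$ for almost all $P$, and there
\[
G_\beta(q)=\int_{(0,\infty)^d}|\cF_\delta(q)|^2\rho_\beta(P)\,dP .
\]
\end{lemma}

The two inequalities are essential, because discrete terms appear when they
fail; see \cite{ZZ} and \cite[\S1.4]{GKRV1}.

We also need to cut the sphere along a single circle, with any number of
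points on either side. Call $\beta\in(0,Q)^k$ \emph{heavy} if $\sum\beta_j>Q$;
this forces $k\geq2$. On $\cD_k=\cC_k\cap(\DD^*)^k$ consider the operators
\[
\cL_l=\sum_{j=1}^k\Bigl(z_j^{l+1}\frac\del{\del z_j}+(l+1)\Delta_jz_j^l\Bigr),
\qquad l\geq0,
\]
and let $\cL_\nu$ be their ordered product corresponding to a partition $\nu$.
Let $\mathsf G_\delta^{\nu\nu'}$ be the inverse Gram matrix of the Verma module
of highest weight $\delta$. For two groups of variables $z$ and $w$ put
\[
B_N(\delta)=\sum_{|\nu|=|\nu'|=N}\mathsf G_\delta^{\nu\nu'}\cL^z_\nu\cL^w_{\nu'} .
\]
We write $\overline D$ for the complex conjugate of an operator $D$, and
$f^\dagger(w)=\overline{f(\bar w)}$.

\begin{lemma}\label{sew}
To every heavy $\beta$ there corresponds a continuous function $f_\beta(P,z)$
on $(0,\infty)\times\cD_k$ with the following properties.
\begin{itemize}
\item[(i)] $f_\beta(P,\lambda z)=|\lambda|^{2(\delta-\sum\Delta_j)}f_\beta(P,z)$
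for $0<|\lambda|\leq1$.
\item[(ii)] If $k=2$, then
$f_\beta=C_\beta(P)|z_1-z_2|^{2(\delta-\Delta_1-\Delta_2)}$ with $C_\beta(P)\neq0$.
\item[(iii)] If $\beta$ and $\beta'$ are heavy, then, up to a positive constant,
\[
\prod_j|w_j|^{-4\Delta_j'}\,Z_{\beta,\beta'}(z,1/w)=
\sum_{N,\tilde N\geq0}\int_0^\infty
B_N(\delta)\overline{B_{\tilde N}(\delta)}
\bigl(f_\beta(P,z)f^\dagger_{\beta'}(P,w)\bigr)\,dP .
\]
The integrands, defined as distributions, are continuous functions of $(z,w)$,
and the sum of the integrals of their moduli is locally bounded.
\end{itemize}
\end{lemma}
\begin{proof}
We indicate how this is read off from \cite{GKRV1}. There a vector
$U_\beta(z)$ of the Liouville Hilbert space is attached to the insertions in
the unit disk, and the left side of (iii) is a positive multiple of
$\langle U_\beta(z),U_{\beta'}(\bar w)\rangle$. Put
$f_\beta=\langle U_\beta(z),\Psi_{Q+\ii P}\rangle$, where
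$\Psi_{b,\nu,\tilde\nu}$ are the generalized eigenvectors of the Hamiltonian
and $\Psi_b=\Psi_{b,\emptyset,\emptyset}$. Part (i) says that $\Psi_{Q+\ii P}$
is a rotation invariant eigenvector of the dilations, and (ii) is the DOZZ
formula. Part (iii) follows from the Plancherel theorem of \cite{GKRV1}, the
Cauchy-Schwarz inequality and the Ward identity
\begin{equation}\label{ward}
\langle U_\beta(z),\Psi_{b,\nu,\tilde\nu}\rangle=
\cL_\nu\overline{\cL_{\tilde\nu}}\,\langle U_\beta(z),\Psi_b\rangle
\end{equation}
at $b=Q+\ii P$. For arbitrary $k$, identity \eqref{ward} is
\cite[Proposition 7.11]{GKRV1}, written in the reflected variables, provided
that $b$ is real, is smaller than a constant depending on $\nu,\tilde\nu$,
and satisfies $b+\sum\beta_j>2Q$.

The passage to $b=Q+\ii P$, made in \cite[\S7]{GKRV1} for $k=2$, is the same for
all $k$. The pairings are analytic in $b$ in the strip
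$|\Rea b-Q|<\sum\beta_j-Q$ by \cite[Theorem 1.2]{BGKRV}, and real-analytic in the
momenta $\beta_j<Q$ by \cite[\S7]{GKRV1}. Add auxiliary insertions of such a
large total momentum that the strip contains an interval on which \eqref{ward}
is known. Then \eqref{ward} holds at $Q+\ii P$. Now continue the auxiliary
momenta to $0$, where the auxiliary points drop out of both sides.
\end{proof}

Finally, we say that a continuous function $f$ on a domain in $\CC^k$ belongs
to the \emph{class $\cP$} if $D\overline Df\geq0$, as a distribution, for every
holomorphic differential operator $D$ with constant coefficients (including
$D=1$). The condition is local. Among continuous functions it is preserved by
sums, by integration against positive measures, and by distributional limits.
Parts (ii) and (iii) of the next lemma go back to Calabi \cite{Cal}.

\begin{lemma}\label{P}
{\rm(i)} If $f\in\cP$ on the polydisk of radius $r$ centered at $a$, then $f$
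is real-analytic, and for all multi-indices $A,B$
\[
|\del^A\bar\del^Bf(a)|\leq A!\,B!\,r^{-|A|-|B|}\sup f .
\]

{\rm(ii)} $f\in\cP$ if and only if locally $f=\|F\|^2$ for a holomorphic map
$F$ into a Hilbert space. Hence $\cP$ makes sense on complex manifolds. It is
preserved by products, by holomorphic pull-backs, by $f\mapsto f^\dagger$, and
by $D\overline D$ for any holomorphic differential operator $D$. On a connected
manifold, $F$ can be defined on the universal cover so that the deck
transformations act on it by unitary operators.

{\rm(iii)} A real-analytic function on a connected complex manifold that
belongs to $\cP$ on a non-empty open set belongs to $\cP$ everywhere.
\end{lemma}
\begin{proof}
For a smooth function $u$ of one variable, the mean $m_u(r)$ over the circle
$|z-a|=r$ satisfies
\[
m_u(r)=u(a)+4\int_0^rt\log(r/t)\,m_{\del\bar\del u}(t)\,dt .
\]
If $(\del\bar\del)^ju\geq0$ for all $j$, induction gives
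$m_u(r)\geq r^{2j}(\del\bar\del)^ju(a)/j!^2$. For smooth $f$, applying this in
each variable proves the estimate with $A=B$. The general case follows because
the matrix $(\del^A\bar\del^Bf(a))$ is positive semi-definite. Mollification
preserves $\cP$, so the estimate holds for continuous $f$ too, and it implies
analyticity.

If the Taylor coefficients of a real-analytic function at $a$ form a positive
semi-definite matrix, this is the Gram matrix of some vectors $F_A$, and the
function equals $\|\sum F_A(z-a)^A\|^2$ near $a$. Conversely,
$D\overline D\|F\|^2=\|DF\|^2$. Thus the set of points where the Taylor matrix
is semi-definite is both open and closed, which gives (iii). The function $f$
determines $\langle F(z),F(w)\rangle$ by polarization, and the closed span of
the values of $F$ is the same on all open subsets of a connected domain. So,
if we require these values to span, $F$ is locally unique up to a unique
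unitary operator, and it continues along all paths. This proves (ii).
\end{proof}

\section{Correlation functions and holomorphic factorization}

Lemma \ref{boot} gives positivity once two points of large momentum are added
to the configuration. We first show that these two points can be stripped off.

\begin{lemma}\label{strip}
Let $\beta$ be heavy, and let $b\in(Q/2,Q)$ be such that $b+\beta_j>Q$ for all
$j$. Then $\overline{C_{(b,b)}(P)}\,f_\beta(P,\cdot)\in\cP$ on $\cD_k$ for every
$P>0$.
\end{lemma}
\begin{proof}
Fix $z^0\in\cD_k$. Choose $w\in\cD_2$ so that the numbers
$|(1-w_1z_j^0)/(1-w_2z_j^0)|$ are distinct, and put
$Z^*(z)=Z_{\beta,(b,b)}(z,1/w)$. Sending $1/w_1,1/w_2$ to $0,\infty$ and ordering
the other points by modulus, we see from Lemma \ref{boot} that $Z^*\in\cP$ near
$z^0$. On the other hand, by Lemma \ref{sew}, on all of $\cD_k$
\begin{equation}\label{Zstar}
Z^*=\sum_{N,\tilde N}\int_0^\infty A_N(\delta)\overline{A_{\tilde N}(\delta)}\,
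g(P,\cdot)\,dP .
\end{equation}
Here $g(P,\cdot)$ is a positive multiple of
$\overline{C_{(b,b)}(P)}f_\beta(P,\cdot)$, $A_0=1$, and $A_N(\delta)$ is a linear
combination of the $\cL_\nu$, $|\nu|=N$, with coefficients rational in $\delta$.
We have $\cL_0g=\overline{\cL_0}g=\delta g$, and $A_N$ raises the eigenvalue of
$\cL_0$ by $N$.

We invert $\sum A_N$ up to a given level $L$. Define
\[
R_0=1,\qquad R_N(\delta)=-\sum_{j=1}^NR_{N-j}(\delta+j)A_j(\delta).
\]
Take a real polynomial $p\neq0$ such that $p(\delta+N)R_N(\delta)$ is polynomial
in $\delta$ for all $N\leq L$. Let $T_N$ be the differential operator obtained
from it by writing the powers of $\delta$ on the right and replacing $\delta$ by
$\cL_0$. Then $T=T_0+\dots+T_L$ does not depend on $P$, and
\begin{equation}\label{inv}
T_0\,g=p(\delta)g,\qquad\sum_{j=0}^NT_{N-j}A_j(\delta)\,g=0\quad(1\leq N\leq L).
\end{equation}

Let $D$ be a polynomial in the operators $z_j\del/\del z_j$, and let $\psi\geq0$
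be a test function supported near $z^0$. For $\lambda\in\DD^*$ put
\[
H(\lambda)=|\lambda|^{2\sum\Delta_j}\int\psi(z)\,
\bigl(DT\,\overline{DT}Z^*\bigr)(\lambda z)\,d^{2k}z .
\]
Substitute \eqref{Zstar}, move the derivatives onto $\psi$, and collect the terms
of equal homogeneity. By Lemma \ref{sew}, (i) and (iii),
\[
H(\lambda)=\sum_{N,\tilde N}\lambda^N\bar\lambda^{\tilde N}
\int_0^\infty|\lambda|^{2\delta}h_{N\tilde N}(P)\,dP,\qquad
\sum_{N,\tilde N}\int_0^\infty|h_{N\tilde N}|\,dP<\infty,
\]
and by \eqref{inv}
\[
h_{00}(P)=p(\delta)^2\int\psi\,D\overline Dg(P,\cdot),\qquad
h_{NN}=0\quad(1\leq N\leq L).
\]
Thus $H$ is real-analytic on $\DD^*$. It belongs to $\cP$ for $\lambda$ close to
$1$, and hence on all of $\DD^*$ by Lemma \ref{P}(iii). So does its average over
rotations. This average equals $\int|\lambda|^{2t}d\sigma(t)$, where the finite
measure $\sigma$ is the sum over $N$ of the images of $h_{NN}\,dP$ under
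$t=\delta+N$. Applying $r(\lambda\del_\lambda)$ and its conjugate at
$\lambda=1/2$, we get
\[
\int|r(t)|^2\,4^{-t}\,d\sigma(t)\geq0\quad\text{for every polynomial }r .
\]
The measure $4^{-t}|\sigma|$ has an exponential moment, so polynomials are dense
in its $L^2$ space. Therefore $\sigma\geq0$. Only $h_{00}$ contributes to
$\sigma$ on $t<Q^2/4+L+1$, and $L$ is arbitrary. Hence
$\int\psi\,D\overline Dg(P,\cdot)\geq0$ for almost all $P$, and for all $P$ by
continuity. This is the definition of $\cP$ in the coordinates $\log z_j$.
\end{proof}

\begin{theorem}\label{T1}
Let $\gamma\in(0,2)$, and let the orders satisfy $\alpha_i\in(0,1)$ and
$\sum\alpha_i>2$. Then $Z_\beta\in\cP$ on $\cC_n$ and on $\cZ_n$. In other words,
$Z_\beta=\|F\|^2$, where $F$ is a holomorphic map of the universal cover into a
Hilbert space $\cH$, with unitary monodromy.
\end{theorem}
\begin{proof}
Suppose first that a circle centered at $0$ separates the points, all non-zero,
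into two heavy groups. After a dilation this is the unit circle. Apply
Lemma \ref{strip} to both groups with the same $b$. The phases of $C_{(b,b)}$
cancel, so the product $f f^\dagger$ in Lemma \ref{sew}(iii) belongs to $\cP$.
The part of that formula with $N,\tilde N,P\leq L$ is the integral of
$B\overline B(ff^\dagger)$, where $B=\sum_{N\leq L}B_N(\delta)$, so it belongs to
$\cP$. Letting $L\to\infty$, we get $Z_\beta\in\cP$ near the given configuration.

In general such a circle does not exist, and we split one of the points. After
a translation and a relabeling, $0<|z_1|<\dots<|z_n|$ on a small closed ball
around the given configuration. Since $\sum\beta_i>2Q$, there are an index $j$
and numbers $b',b''>0$ with $b'+b''=\beta_j$ such that
\[
\beta_1+\dots+\beta_{j-1}+b'>Q,\qquad b''+\beta_{j+1}+\dots+\beta_n>Q .
\]
Let $Z^\eps(z)$ be the $(n+1)$-point function in which $z_j$ is replaced by
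$(1-\eps)z_j$ and $(1+\eps)z_j$, with momenta $b'$ and $b''$. For small $\eps$ the
first case applies near every point of the ball, so $Z^\eps\in\cP$ there. As
$\eps\to0$, the functions $|2\eps z_j|^{b'b''}Z^\eps(z)\in\cP$ converge uniformly
to $Z_\beta(z)$, by the continuity under collisions. Hence $Z_\beta\in\cP$ on
$\cC_n$, and on $\cZ_n$ by M\"obius covariance.
\end{proof}

\section{Quantum action and K\"ahler metrics on $\cM_{0,n}$}

By Theorem \ref{T1}, the Levi form of $\log Z_\beta$ on a tangent vector $v$ is
\begin{equation}\label{FS}
\frac{\|F\|^2\|\del_vF\|^2-|\langle\del_vF,F\rangle|^2}{\|F\|^4}\geq0 .
\end{equation}
To exclude equality at every point, we need a large supply of components of
$F$. We show first that almost all conformal blocks occur among them, even when
Lemma \ref{boot} does not apply. We then use the blocks to approximate
elementary functions.

In the next three lemmas $\beta\in(0,Q)^n$ and $\sum\beta_i>2Q$. Let $\beta(t)$,
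$0\leq t\leq1$, be a segment in $(0,Q)^n$ with $\beta(0)=\beta$, along which
$\beta_1$ and $\beta_n$ increase, the other momenta are fixed, and whose end
point $\beta(1)$ satisfies the hypotheses of Lemma \ref{boot}.

\begin{lemma}\label{anal}
There are a connected complex neighborhood $\cU$ of $[0,1]$ and a number $A>0$
such that, for every $q\in(\DD^*)^d$, the function $t\mapsto G_{\beta(t)}(q)$
extends holomorphically to $\cU$, and
\[
|G_{\beta(t)}(rq)|\leq C(q)\,r^{-A},\qquad t\in\cU,\quad0<r\leq1 .
\]
\end{lemma}
\begin{proof}
We follow the method of \cite{KRV2}, keeping track of $r$. Only the factor
$\EE M_\zeta^{-s}$ needs attention, where $\zeta$ is the configuration
corresponding to $rq$. Let $M^{(k)}_\beta$, $k\geq1$, be the part of the integral
$M_\zeta$ over $e^{-k}<|x|<e^k$. The means of $X$ over the circles $|x|=e^{-l}$
and $|x|=e^l$ form a Gaussian vector $\xi_l\in\RR^2$ with covariance matrix $l$
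times the identity. Between the circles its covariance with $X(x)$ is
$(\log(|x|_+/|x|),\log|x|_+)$. Let $\beta'$ be obtained from a point $\beta$ of
the segment by adding $\eta\in\RR^2$ to $(\beta_1,\beta_n)$. By Girsanov's
theorem, for $l\geq k$,
\[
\Phi_k(\beta'):=\EE\bigl(M_{\beta'}^{(k)}\bigr)^{-s'}
=\EE\Bigl[e^{\eta\cdot\xi_l-l\,\eta\cdot\eta/2}\bigl(M_\beta^{(k)}\bigr)^{-s'}\Bigr],
\qquad s'=s(\beta').
\]
The right side is holomorphic in $\eta\in\CC^2$ as long as $\Rea s'>0$, and it
continues $\Phi_k$ analytically. Take $\eta$ imaginary and bounded, and
$l=k+1$. For $0<p\leq1$ we get
\[
|\Phi_{k+1}-\Phi_k|\leq Ce^{(k+1)|\eta|^2/2}\,
\EE\Bigl[\bigl(M^{(k+1)}_\beta-M^{(k)}_\beta\bigr)^{p/2}
\bigl(M_\beta^{(1)}\bigr)^{-\Rea s'-p/2}\Bigr].
\]
Since $|\zeta_j|\leq1$ for $j<n$ and the momenta are positive, the integrand of
$M_\zeta$ is bounded below by a positive constant. So the negative moments of
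$M^{(1)}_\beta$ are bounded independently of $r$.

The distances between $\zeta_1,\dots,\zeta_{n-1}$ are at least $cr^d$, with
$c=c(q)>0$. Thus at each $x$ all the factors $|x-\zeta_j|^{-\gamma\beta_j}$,
except that of the nearest point, are bounded by $C(q)$ times a fixed power of
$1/r$. For small $p$, estimate \eqref{mom} at $0$ and at $\infty$ now gives
\[
\EE\bigl(M^{(k+1)}_\beta-M^{(k)}_\beta\bigr)^p\leq C(q)\,r^{-A'}e^{-\theta k}
\]
when $e^{-k}<cr^d/2$. For the other $k$ the same bound holds, with a larger
$A'$, because \eqref{mom} bounds $\EE M_\zeta^p$ by $C(q)$ times a fixed power of
$1/r$. Here $\theta$ and $A'$ depend neither on $q$ nor on the point of the
segment. By the Cauchy-Schwarz inequality, $\Phi_k$ converges uniformly for
$|\eta|^2\leq\theta/2$, and the limit has the required bound.
\end{proof}

\begin{lemma}\label{J}
Write $G_\beta=\|F\|^2$ on the universal cover of $(\DD^*)^d$, as Theorem
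\ref{T1} allows. There is a linear contraction $J:\cH\to L^2(\rho_\beta\,dP)$
such that $JF(q)$ is the function $P\mapsto\cF_\delta(q)$.
\end{lemma}
\begin{proof}
We compare two expansions in the functions $q^x\bar q^{\tilde x}$, where
$x,\tilde x\in\RR^d$ and $x-\tilde x\in\ZZ^d$. Put $\lambda=x+\tilde x$ and
$|\lambda|=\sum\lambda_a$.

The monodromies of $F$ are commuting unitary operators $e^{2\pi\ii\Theta_a}$.
Let $\mathsf E$ be the joint spectral measure of $\Theta$ on $[0,1)^d$. The map
$q^{-\Theta}F(q)$ is single-valued, so it has an absolutely convergent Laurent
series $\sum F_Nq^N$. By \eqref{Z}, $G_\beta$ is bounded by a power of
$\prod|q_a|^{-1}$ near $q=0$, so the indices $N_a$ that occur are bounded below.
Thus
\[
G_\beta(q)=\sum_{N,\tilde N}\int q^{\theta+N}\bar q^{\,\theta+\tilde N}
\langle\mathsf E(d\theta)F_N,F_{\tilde N}\rangle
=\int q^x\bar q^{\tilde x}\,d\sigma(x,\tilde x)
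\]
for a locally finite complex measure $\sigma$, and the integral converges
absolutely. Let $\sigma_t'$ be the sum over $N,\tilde N$ of the images of
$b_Nb_{\tilde N}\rho_{\beta(t)}dP$ under $P\mapsto(\delta+N,\delta+\tilde N)$,
the $b_N$ being computed at $\beta(t)$. For $t$ in an interval $[t_0,1]$,
$0<t_0<1$, Lemma \ref{boot} gives
$G_{\beta(t)}(q)=\int q^x\bar q^{\tilde x}d\sigma'_t$. This integral converges
absolutely, with a bound uniform in $t$. Indeed, by the Cauchy-Schwarz
inequality and Parseval's identity, $\int|q^x\bar q^{\tilde x}|\,d|\sigma_t'|$ is at
most $C(q)$ times the mean of $G_{\beta(t)}$ over the torus with radii
$|q_a|^{1/2}$.

The continuation of $\rho_{\beta(t)}$ to complex $t$ has poles, which we now
cancel. Shrink $\cU$ so that $\kappa$ is holomorphic, and the real parts of the
momenta lie in $(0,Q)$, near its closure. The zeros of $\Upsilon$ in the strip
$-Q/2<\Rea x<Q$ are the simple zeros $-k\gamma/2$, $0\leq k<Q/\gamma$. So the
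denominator of \eqref{rho} vanishes only through the factors
\[
P_1^2+(\beta_1+\beta_2+k\gamma-Q)^2=4\bigl(\delta_1-\Delta(\beta_1+\beta_2+k\gamma)\bigr)
\]
and the similar factors at the other end of the chain. Let $\tau_a$ be the
operator that replaces $q_a$ by $q_a/e$. For an integer $L$ put
\[
\Lambda=\prod_{0\leq k<Q/\gamma}\ \prod_{l=0}^L
\bigl(\tau_1-e^{-2\Delta(\beta_1+\beta_2+k\gamma)-l}\bigr)
\bigl(\tau_d-e^{-2\Delta(\beta_{n-1}+\beta_n+k\gamma)-l}\bigr),
\]
with momenta $\beta(t)$. It multiplies $q^x\bar q^{\tilde x}$ by the function
$\ell_t(\lambda)$ obtained by substituting $e^{-\lambda_a}$ for $\tau_a$. If
$\lambda=2\delta+N+\tilde N$ and $|\lambda|\leq L$, the factors with
$l=N_1+\tilde N_1$ and $l=N_d+\tilde N_d$ cancel all the poles. Therefore, for
fixed $q$,
\[
R(r,t)=(\Lambda G_{\beta(t)})(rq)-
\int_{|\lambda|\leq L}r^{|\lambda|}q^x\bar q^{\tilde x}\,\ell_t\,d\sigma_t'
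\]
is holomorphic in $t\in\cU$. It is $O(r^{-A})$ on $\cU$ by Lemma \ref{anal}, and
$O(r^L)$ on $[t_0,1]$. By the two constants theorem,
\[
R(r,0)=O(r^K),\qquad K=\vartheta L-A,
\]
where $\vartheta\in(0,1)$ is the harmonic measure of $[t_0,1]$ in
$\cU\setminus[t_0,1]$ at the point $0$. Neither $\vartheta$ nor $A$ depends on
$L$ or $q$.

The terms with $|\lambda|\geq K$ contribute $O(r^K)$ to $R(r,0)$. Hence the entire
function of exponential type
\[
y\longmapsto\int_{|\lambda|<K}e^{y(K-|\lambda|)}q^x\bar q^{\tilde x}\,
\ell_0\,d(\sigma-\sigma_0')
\]
is bounded on the positive real axis. It is also bounded for $\Rea y\leq0$ and
tends to $0$ as $y\to-\infty$. By the Phragm\'en-Lindel\"of principle it vanishes.
Take $y=0$ and let $q$ vary. The uniqueness theorem for Fourier-Laplace
transforms gives $\ell_0\sigma=\ell_0\sigma_0'$ on $|\lambda|<K$. The function
$\ell_0$ can vanish only if the fractional part $\{x\}$ lies in a finite union
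$\Sigma$ of hyperplanes, which is independent of $L$. Letting $L\to\infty$, we
conclude that $\sigma=\sigma_0'$ wherever $\{x\}\notin\Sigma$.

This equality says exactly that the assignment
\[
J:\ \phi(\Theta)F_N\longmapsto\phi(\{\delta\})\,b_{N-\lfloor\delta\rfloor}(\delta)
\]
preserves scalar products, where $\phi$ ranges over bounded Borel functions
vanishing on $\Sigma$, and $b_N=0$ for $N\notin\ZZ_{\geq0}^d$. Extend $J$ by
linearity and continuity, and by zero on the orthogonal complement. That
complement contains the range of $\mathsf E(\Sigma)$, and
$\{\delta\}\notin\Sigma$ for almost all $P$. So applying $J$ to
$F(q)=\sum q^{\Theta+N}F_N$ gives $\cF_\delta(q)$. The series converges absolutely
in $L^2$, and hence for almost all $P$.
\end{proof}

Let $\Omega=\{0<|z_1|<\dots<|z_n|\}\subset\cC_n$, and let $\widetilde\Omega$ be its
universal cover. Fix a small ball $\Omega_0\subset\widetilde\Omega$ on which all the
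ratios $|z_j/z_{j+1}|$ are small, so that $q\in(\DD^*)^d$ there. A dot denotes the
standard bilinear form on $\CC^3$.

\begin{lemma}\label{free}
Let $k_1,\dots,k_n\in\CC^3$ satisfy $k_j\cdot k_j=2\Delta_j$ and $\sum k_j=0$.
Suppose that the vectors $K_a=k_1+\dots+k_{a+1}$, $1\leq a\leq d$, are real and
non-zero. Then, locally uniformly on $\widetilde\Omega$,
\[
\prod_{i<j}(z_j-z_i)^{k_i\cdot k_j}=\lim_{L\to\infty}\sum_{N\in\{0,\dots,L\}^d}g_N(z),
\]
where $g_N$ is holomorphic on $\widetilde\Omega$ and coincides on $\Omega_0$ with a
constant multiple of $e(z)\cF_\delta(q)$, $\delta_a=|K_a|^2/2+N_a$.
\end{lemma}
\begin{proof}
We use standard facts on Virasoro modules and free fields \cite{KR}. For
$K\in\CC^3$ let $\mathfrak F_K$ be the tensor product of the Fock module of three
free bosons, with modes $a_l$ and momentum $a_0=K$, and the irreducible vacuum
Virasoro module of central charge $c_L-3>1$. It has central charge $c_L$, and
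$L_0=K\cdot K/2+\mathsf N$, where $\mathsf N$ is the level. For real $K\neq0$ it
is unitary, and hence an orthogonal sum of Verma modules. Let $\Pi_N$ be the
orthogonal projection onto the sum of those of highest weight $|K|^2/2+N$. It
commutes with the Virasoro algebra.

The operators from $\mathfrak F_K$ to the completion of $\mathfrak F_{K+k}$ given by
\[
Y_k(z)=z^{k\cdot K}\exp\Bigl(\sum_{l>0}\frac{k\cdot a_{-l}}l\,z^l\Bigr)
\exp\Bigl(-\sum_{l>0}\frac{k\cdot a_l}l\,z^{-l}\Bigr)
\]
are primary fields of weight $k\cdot k/2$, and the product in the lemma equals
$\langle0|Y_{k_n}(z_n)\cdots Y_{k_1}(z_1)|0\rangle$. Define $g_N$ by inserting
$\Pi_{N_a}$ at the intermediate module $\mathfrak F_{K_a}$ for each $a$.

For $0<\eps<1$ the operator $\eps^{\mathsf N}Y_k(1)\eps^{\mathsf N}$ is bounded.
Indeed, it has the form $(e^{u}\eps^{\mathsf N})(e^{u'}\eps^{\mathsf N})^*$, where
$u,u'$ are creation operators of square-summable vectors, and $\mathsf N$
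dominates the number of particles. Moreover,
$Y_k(z)=z^{k\cdot K}z^{\mathsf N}Y_k(1)z^{-\mathsf N}$, so that consecutive fields
are separated by the contractions $(z_j/z_{j+1})^{\mathsf N}$. It follows that the
$g_N$ are holomorphic on $\widetilde\Omega$ and that the partial sums are locally
bounded. They converge because $\sum_{N\leq L}\Pi_N\to1$ strongly.

Finally, $g_N$ is M\"obius covariant, since the vacuum is invariant. It is a
finite sum of matrix elements of chains of primary fields between Verma modules
of highest weights $\delta_a$. By the definition of the conformal block, each of
them is a multiple of $e\cF_\delta$.
\end{proof}

We can now prove the main result of the paper.

\begin{theorem}\label{T2}
Let $n\geq4$ and $\gamma\in(0,2)$, and let the orders satisfy $\alpha_i<1$ and
$\sum\alpha_i>2$. The function $-S_{\alpha,\gamma}$ is a K\"ahler potential on
$\cZ_n\cong\cM_{0,n}$ if and only if all $\alpha_i$ are positive. In this case the
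map $F$ of Theorem \ref{T1} defines a holomorphic immersion of the
Teichm\"uller space $\widetilde{\cZ}_n$ into the projective space of $\cH$, and the
K\"ahler metric
\[
\left\langle\frac\del{\del z_i},\frac\del{\del z_k}\right\rangle_{\alpha,\gamma}
=-\frac{\del^2S_{\alpha,\gamma}}{\del z_i\,\del\bar z_k}
\]
is $4\pi/Q^2$ times the induced Fubini-Study metric \eqref{FS}.
\end{theorem}
\begin{proof}
Let all $\alpha_i>0$. We work on $\cC_n$, where $\log Z_\beta$ differs from the
pull-back of the corresponding function on $\cZ_n$ by a pluriharmonic function.
Suppose that \eqref{FS} vanishes on a vector $v$ at a point $z$, so that
$\del_vF=\lambda F$ at this point for some $\lambda\in\CC$. We must show that $v$
annihilates all cross-ratios. After a translation and a relabeling, $z\in\Omega$.

By Lemma \ref{J} and the uniqueness of $F$, there is a contraction $J$ with
$JF=e\cF_\delta$ on $\Omega_0$. The map $JF$ is holomorphic on $\widetilde\Omega$
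with values in $L^2(\rho_\beta\,dP)$, and $\rho_\beta>0$. Expanding it in Taylor
series on countably many polydisks, we see that for almost every
$\delta\in(Q^2/4,\infty)^d$ the function $e\cF_\delta$ continues holomorphically to
$\widetilde\Omega$ and satisfies
\begin{equation}\label{null}
\del_v(e\cF_\delta)=\lambda\,e\cF_\delta\quad\text{at the points over }z .
\end{equation}

We now choose vectors for Lemma \ref{free}. Let $k_3,\dots,k_{n-2}\in\RR^3$ be
arbitrary with $|k_j|^2=2\Delta_j>0$. Let $K\in\RR^3$ be arbitrary with $|K|$
large, and put $K'=K+k_3+\dots+k_{n-2}$. At the ends of the chain we take
\emph{complex} vectors:
\begin{align*}
k_1&=tK+y,&k_2&=(1-t)K-y,&t&=\tfrac12+(\Delta_1-\Delta_2)/|K|^2,\\
k_n&=-t'K'+y',&k_{n-1}&=-(1-t')K'-y',&t'&=\tfrac12+(\Delta_n-\Delta_{n-1})/|K'|^2 .
\end{align*}
Here $y,y'\in\ii\RR^3$ are orthogonal to $K$ and $K'$ respectively, and
\[
y\cdot y=2\Delta_1-t^2|K|^2<0,\qquad y'\cdot y'=2\Delta_n-t'^2|K'|^2<0 .
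\]
The hypotheses of Lemma \ref{free} hold, with $K_1=K$, $K_d=K'$ and
$|K_a|^2/2>Q^2/4$. The map $(K,k_3,\dots,k_{n-2})\mapsto(|K_a|^2)_{a=1}^d$ is a
submersion wherever no $k_{a+2}$, $a<d$, is parallel to $K_a$. So, for almost all
choices, \eqref{null} holds for all the countably many blocks in
Lemma \ref{free}. Passing to the limit in that lemma, we obtain
\begin{equation}\label{lin}
\sum_{i<j}a_{ij}\,k_i\cdot k_j=\lambda,\qquad a_{ij}=\frac{v_j-v_i}{z_j-z_i}.
\end{equation}
By continuity, \eqref{lin} holds for all choices.

Put $p_j=a_{1j}-a_{2j}$ for $j\geq3$. Replacing $y$ by $-y$ in \eqref{lin} and
subtracting gives $\sum_{j\geq3}p_j\,y\cdot k_j=0$. Doing the same with $y'$ in this
relation gives $(p_n-p_{n-1})\,y\cdot y'=0$. Two planes in $\RR^3$ have a common
line, so we can make $y\cdot y'\neq0$; hence $p_{n-1}=p_n$. Since
$\sum_{j\geq3}k_j=-K$ is orthogonal to $y$, we are left with
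\[
\sum_{j=3}^{n-2}(p_j-p_n)\,y\cdot k_j=0 .
\]
For fixed $K$ and $y$ these $k_j$ range independently over spheres, so all the
$p_j$ are equal. But $p_j=\del_v\log\frac{z_j-z_1}{z_j-z_2}$. Thus $v$ annihilates
the cross-ratios of $(z_1,z_2,z_j,z_n)$, $3\leq j<n$, which are coordinates on
$\cM_{0,n}$. This proves that the form \eqref{FS} is positive definite on $\cZ_n$,
and the remaining assertions for positive orders follow from \eqref{Sq}.

For the converse we may assume, by M\"obius covariance, that $\alpha_1\leq0$. If
$\alpha_1=0$, then $Z_\beta$ does not depend on $z_1$. If $\alpha_1<0$, fix the
other points and consider $u(z_1)=\log\EE M_z^{-s}$, which differs from
$\log Z_\beta$ by a harmonic function on $\CC\setminus\{z_2,\dots,z_{n-1}\}$.
Fix two disjoint closed disks, and restrict the integral $M_z$ to the one
farther from $z_1$. This gives
\[
u(z_1)\leq C-s\gamma|\beta_1|\log|z_1|_+ .
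\]
If $u$ were subharmonic, it would extend to a subharmonic function on $\CC$
tending to $-\infty$ at infinity, contrary to the maximum principle. So in this
case $-S_{\alpha,\gamma}$ is not even plurisubharmonic.
\end{proof}

\section{Accessory parameters and the semi-classical limit}

In this section the orders are fixed and positive, and $\gamma\to0$. All
estimates are uniform on compact subsets of $\cZ_n$. Let $m$ be the probability
measure $e^\vphi d^2x/2\pi\chi$, and put
\[
U(x)=\int\log|x-y|\,dm(y),\qquad I=\int U\,dm,\qquad w=\frac\vphi4+U-\frac I2 .
\]
The field $Y=X-X(m)$, where $X(m)=\int X\,dm$, has covariance
\[
C(x,y)=-\log|x-y|+U(x)+U(y)-I .
\]
As in \cite{LRV}, we extract the classical action by a Girsanov transformation.
With the normalization $\beta=Q\alpha$ the result takes a simple exact form.

\begin{lemma}\label{girs}
$S_{\alpha,\gamma}=S_\alpha-\dfrac{4\pi}{Q^2}\log R_\gamma$, where
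\[
R_\gamma=\EE\,W^{-s},\qquad W=\int e^{\gamma^2w}\,\wick{e^{\gamma Y}}\,dm .
\]
\end{lemma}
\begin{proof}
By the Liouville equation and \eqref{as}, there is a constant $\vphi_\infty$ such
that
\begin{equation}\label{pot}
\vphi(x)=-2\sum_{i<n}\alpha_i\log|x-z_i|+2\chi U(x)+\vphi_\infty .
\end{equation}
Let $\vphi_i$ be the limit of $\vphi+2\alpha_i\log|x-z_i|$ at $z_i$. Green's
formula in \eqref{action}, followed by \eqref{pot}, gives
\begin{align*}
S_\alpha&=2\pi\chi-\pi\chi\int\vphi\,dm-\pi\sum_{i<n}\alpha_i\vphi_i
+\pi(2-\alpha_n)\vphi_\infty\\
&=2\pi\chi+4\pi\sum_{i<j<n}\alpha_i\alpha_j\log|z_i-z_j|
-2\pi(\chi^2I+\chi\vphi_\infty).
\end{align*}

Put $a=\int\log|x|_+dm$. The covariance of $X(x)$ and $X(m)$ is
$g(x)=\log|x|_++a-U(x)$, and the variance of $X(m)$ is $\sigma^2=2a-I$. Since
$\gamma\sum\beta_i-4=\gamma^2(s+1)$, we have
\[
M_z=e^{\gamma X(m)}\int\prod_{i<n}|x-z_i|^{-\gamma\beta_i}\,|x|_+^{\gamma^2(s+1)}
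e^{-\gamma^2g+\gamma^2\sigma^2/2}\,\wick{e^{\gamma Y}}\,d^2x .
\]
In $\EE M_z^{-s}$, the factor $e^{-\gamma sX(m)}$ contributes
$e^{\gamma^2s^2\sigma^2/2}$ and shifts $Y$ by $-\gamma s(g-\sigma^2)$. By
\eqref{pot}, the density in front of $\wick{e^{\gamma Y}}$ after the shift is
\[
\exp\bigl(\vphi+\gamma^2w-\gamma Q\vphi_\infty/2+\gamma^2s(a-I)\bigr).
\]
As $\gamma s=Q\chi$, we obtain
$(2\pi\chi)^s\,\EE M_z^{-s}=e^{Q^2(\chi^2I+\chi\vphi_\infty)/2}R_\gamma$. It remains
to substitute this in \eqref{Sq}.
\end{proof}

\begin{lemma}\label{exp}
There are locally bounded functions $A_j$ on $\cZ_n$, vanishing for odd $j$ and
with $A_0$ locally bounded away from zero, such that
$R_\gamma=\sum_{j<L}A_j\gamma^j+O(\gamma^L)$ for every $L$.
\end{lemma}
\begin{proof}
By \eqref{as}, the density of $m$ with respect to the spherical measure lies in
$L^p$ for some $p>1$, while $w$ and $C$ have only logarithmic singularities. So
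$\exp\eta(|w(x)|+|w(y)|+|C(x,y)|)$ is integrable with respect to $m\otimes m$ for
some $\eta>0$. In the chaos expansion
\[
W=\sum_{j,k\geq0}\gamma^{2j+k}W_{jk},\qquad
W_{jk}=\frac1{j!\,k!}\int w^j\,\wick{Y^k}\,dm,
\]
we therefore have $\EE W_{jk}^2=O(\eta^{-2j-k})$. By hypercontractivity,
$\|W_{jk}\|_p\leq(p-1)^{k/2}\|W_{jk}\|_2$ for $p\geq2$. Also $W_{00}=1$ and
$W_{01}=0$. Thus $W=1+\gamma^2V(\gamma)$, where, for each $p<\infty$, $V$ is a power
series that converges in $L^p$ near $\gamma=0$.

We claim that for every $A>0$
\begin{equation}\label{neg}
\EE\,W^{-A/\gamma^2}=O(1).
\end{equation}
For this we use Ehrhard's inequality \cite{Ehr}, in the manner of \cite{PV}.
Expand $X$ in a series with independent standard Gaussian coefficients, and let
$W_N$ be the conditional expectation of $W$ given the first $N$ of them. Then
$\log W_N$ is a convex function of these coefficients. Hence
$h(t)=\Phi^{-1}\bigl(\PP(\log W_N\leq\gamma^2t)\bigr)$ is concave, $\Phi$ being the
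normal distribution function. Since $\EE(W_N-1)^2=O(\gamma^4)$, there is $B>0$,
independent of $N$ and of small $\gamma$, with $h(-B)\leq-1$ and $h(B)\geq1$. By
concavity, $h(t)\leq t/B$ for $t\leq-B$. This Gaussian tail bound and Fatou's
lemma give \eqref{neg}.

Recall that $s=\chi(2/\gamma^2+1/2)$, and write $-s\log W=\xi+\xi'$ with
$\xi=-2\chi V(0)$. By \eqref{neg} and Fatou's lemma, $e^\xi$ has all moments. The
event $|V|>1/|\gamma|$ has probability $O(\gamma^L)$ for every $L$, so by
\eqref{neg} it can be discarded. On its complement, expanding the logarithm shows
that $\xi'$ has an asymptotic expansion in positive powers of $\gamma$ in every
$L^p$. Since
\[
\Bigl|W^{-s}-e^\xi\sum_{l<L}\frac{\xi'^l}{l!}\Bigr|\leq|\xi'|^L(e^\xi+W^{-s}),
\]
H\"older's inequality gives the expansion of $R_\gamma$, with
$A_0=\EE e^\xi\geq e^{\EE\xi}$. The argument applies to both signs of $\gamma$, and
$R_\gamma$ is even because $Y$ and $-Y$ have the same law.
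\end{proof}

So far no regularity in $z$ has been obtained. It is supplied by Theorem \ref{T1}.

\begin{theorem}\label{T3}
Let $\alpha_i\in(0,1)$ and $\sum\alpha_i>2$. There are smooth functions
$S^{(j)}_\alpha$ on $\cZ_n$ such that, as $\gamma\to0$,
\[
S_{\alpha,\gamma}=S_\alpha+\sum_{j=1}^{L-1}\gamma^{2j}S_\alpha^{(j)}+O(\gamma^{2L})
\]
in the $C^k$ norm on compact subsets of $\cZ_n$, for all $L\geq1$ and $k\geq0$.
\end{theorem}
\begin{proof}
Fix a closed ball in $\cZ_n$, and let $\|\cdot\|_k$ be the $C^k$ norm on it. For a
point $a$ of the ball write $S_\alpha=2\Rea\ell+S'$, where $\ell$ is complex affine
and $S'=O(|z-a|^2)$. By Lemma \ref{girs}, the function
$R_\gamma e^{-Q^2S'/4\pi}$ is a positive multiple of $|e^{Q^2\ell/4\pi}|^2Z_\beta$,
so it belongs to $\cP$. By Lemma \ref{exp} it is $O(1)$ on the polydisk of radius
$\gamma$ centered at $a$. Lemma \ref{P}(i) shows that its derivatives of order $k$
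at $a$ are $O(\gamma^{-k})$. The same is true of $e^{Q^2S'/4\pi}$, and hence
\begin{equation}\label{der}
\|R_\gamma\|_k=O(\gamma^{-k}).
\end{equation}

For $j<L$, solving a Vandermonde system, we find constants $r_l$ such that
\[
A_{j,\gamma}:=\gamma^{-j}\sum_{l=1}^Lr_lR_{\gamma/l}=A_j+O(\gamma^{L-j})
\]
uniformly. The interpolation inequality $\|u\|_k^2\leq C\|u\|_0\|u\|_{2k}$ and
\eqref{der} give
\[
\|A_{j,\gamma}-A_{j,\gamma/2}\|_k=O(\gamma^{L/2-j-k}).
\]
Taking $L$ large and summing over dyadic $\gamma$, we see that $A_j\in C^k$ for
every $k$. The same inequality now gives
$\|R_\gamma-\sum_{j<L}A_j\gamma^j\|_k=O(\gamma^{L/2-k})$. Since $L$ is arbitrary,
the expansion of Lemma \ref{exp} holds in every $C^k$. Take the logarithm and
use Lemma \ref{girs}, where $4\pi/Q^2=\pi\gamma^2(1+\gamma^2/4)^{-2}$.
\end{proof}

By the Ward identity \cite{KRV1}, the normalized expectation of the quantum
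stress-energy tensor, multiplied by $2/Q^2$, has at $z_i$ the principal part
\[
\frac{\alpha_i(2-\alpha_i)}{2(x-z_i)^2}+\frac{c_i^\gamma}{x-z_i},\qquad
c_i^\gamma=\frac2{Q^2}\frac{\del\log Z_\beta}{\del z_i}.
\]
We call $c_i^\gamma$ the \emph{quantum accessory parameters}.

\begin{corollary}
Let $\alpha$ be as in Theorem \ref{T3}. For every $\gamma\in(0,2)$ and
$i,k=1,\dots,n-3$,
\[
c_i^\gamma=-\frac1{2\pi}\frac{\del S_{\alpha,\gamma}}{\del z_i},\qquad
\frac{\del c_i^\gamma}{\del\bar z_k}=\frac1{2\pi}
\left\langle\frac\del{\del z_i},\frac\del{\del z_k}\right\rangle_{\alpha,\gamma},
\]
where $\langle\,\cdot\,,\cdot\,\rangle_{\alpha,\gamma}$ is a K\"ahler metric on
$\cM_{0,n}$. As $\gamma\to0$, the parameters $c_i^\gamma$ and the metric have
complete asymptotic expansions in powers of $\gamma^2$ in the $C^\infty$ topology.
Their leading terms are the classical accessory parameters $c_i$ and the metric
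$\langle\,\cdot\,,\cdot\,\rangle_\alpha$ of Takhtajan and Zograf.
\end{corollary}
\begin{proof}
The two formulas follow from the definitions, the positivity is Theorem
\ref{T2}, and the expansions are obtained by differentiating that of Theorem
\ref{T3}. The leading terms are identified by (I) and (II).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGKRV} G.~Baverez, C.~Guillarmou, A.~Kupiainen, R.~Rhodes and V.~Vargas,
\emph{The Virasoro structure and the scattering matrix for Liouville conformal
field theory}, Probab. Math. Phys. \textbf{5} (2024), 269--320.
\bibitem{BGKRX} G.~Baverez, C.~Guillarmou, A.~Kupiainen, R.~Rhodes and Y.~Xie,
\emph{Virasoro conformal blocks and modular functor from Liouville CFT},
arXiv:2610.03540.
\bibitem{BPZ} A.~A.~Belavin, A.~M.~Polyakov and A.~B.~Zamolodchikov,
\emph{Infinite conformal symmetry in two-dimensional quantum field theory},
Nuclear Phys. B \textbf{241} (1984), 333--380.
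\bibitem{Cal} E.~Calabi, \emph{Isometric imbedding of complex manifolds},
Ann. of Math. \textbf{58} (1953), 1--23.
\bibitem{CMS} L.~Cantini, P.~Menotti and D.~Seminara, \emph{Proof of Polyakov
conjecture for general elliptic singularities}, Phys. Lett. B \textbf{517}
(2001), 203--209.
\bibitem{DKRV} F.~David, A.~Kupiainen, R.~Rhodes and V.~Vargas, \emph{Liouville
quantum gravity on the Riemann sphere}, Comm. Math. Phys. \textbf{342} (2016),
869--907.
\bibitem{Ehr} A.~Ehrhard, \emph{Sym\'etrisation dans l'espace de Gauss},
Math. Scand. \textbf{53} (1983), 281--301.
\bibitem{FS} D.~Friedan and S.~Shenker, \emph{The analytic geometry of
two-dimensional conformal field theory}, Nuclear Phys. B \textbf{281} (1987),
509--545.
\bibitem{GKRV1} C.~Guillarmou, A.~Kupiainen, R.~Rhodes and V.~Vargas,
\emph{Conformal bootstrap in Liouville theory}, Acta Math. \textbf{233} (2024),
33--194; numbering as in arXiv:2005.11530.
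\bibitem{GKRV2} C.~Guillarmou, A.~Kupiainen, R.~Rhodes and V.~Vargas,
\emph{Segal's axioms and bootstrap for Liouville theory}, arXiv:2112.14859.
\bibitem{KR} V.~G.~Kac and A.~K.~Raina, \emph{Bombay lectures on highest weight
representations of infinite dimensional Lie algebras}, World Scientific, 1987.
\bibitem{KRV1} A.~Kupiainen, R.~Rhodes and V.~Vargas, \emph{Local conformal
structure of Liouville quantum gravity}, Comm. Math. Phys. \textbf{371} (2019),
1005--1069.
\bibitem{KRV2} A.~Kupiainen, R.~Rhodes and V.~Vargas, \emph{Integrability of
Liouville theory: proof of the DOZZ formula}, Ann. of Math. \textbf{191} (2020),
81--166.
\bibitem{LRV} H.~Lacoin, R.~Rhodes and V.~Vargas, \emph{The semiclassical limit
of Liouville conformal field theory}, Ann. Fac. Sci. Toulouse Math. \textbf{31}
(2022), 1031--1083.
\bibitem{PV} G.~Paouris and P.~Valettas, \emph{A Gaussian small deviation
inequality for convex functions}, Ann. Probab. \textbf{46} (2018), 1441--1454.
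\bibitem{RV} R.~Rhodes and V.~Vargas, \emph{Gaussian multiplicative chaos and
applications: a review}, Probab. Surv. \textbf{11} (2014), 315--392.
\bibitem{ST} G.~Schumacher and S.~Trapani, \emph{Weil-Petersson geometry for
families of hyperbolic conical Riemann surfaces}, Michigan Math. J. \textbf{60}
(2011), 3--33.
\bibitem{TT} L.~A.~Takhtajan and L.-P.~Teo, \emph{Quantum Liouville theory in the
background field formalism I. Compact Riemann surfaces}, Comm. Math. Phys.
\textbf{268} (2006), 135--197.
\bibitem{TZ} L.~Takhtajan and P.~Zograf, \emph{Hyperbolic $2$-spheres with conical
singularities, accessory parameters and K\"ahler metrics on $\cM_{0,n}$},
Trans. Amer. Math. Soc. \textbf{355} (2003), 1857--1867.
\bibitem{ZZ} A.~B.~Zamolodchikov and Al.~B.~Zamolodchikov, \emph{Conformal
bootstrap in Liouville field theory}, Nuclear Phys. B \textbf{477} (1996),
577--605.
\bibitem{ZT} P.~Zograf and L.~Takhtajan, \emph{On Liouville's equation, accessory
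parameters, and the geometry of Teichm\"uller space for Riemann surfaces of
genus $0$}, Math. USSR-Sb. \textbf{60} (1988), 143--161.
\end{thebibliography}
\end{document}
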